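\documentclass[a4paper,twoside]{article}

\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage{lmodern}
\usepackage{hyperref}

\newtheoremstyle{citing}{3pt}{3pt}{\itshape}{}{\bfseries}{.}{.5em}{\thmnote{#3}}
\theoremstyle{citing}
\newtheorem*{citing}{}
\swapnumbers
\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem*{question}{Questions}
\theoremstyle{definition}
\newtheorem*{introdefinition}{Definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{miniremark}[theorem]{}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Gr}{\mathbf{G}(n,m)}
\newcommand{\oball}[2]{\mathbf{U}(#1,#2)}
\newcommand{\cball}[2]{\mathbf{B}(#1,#2)}
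\newcommand{\HM}{\mathscr{H}}
\newcommand{\LM}{\mathscr{L}}
\newcommand{\mc}{\mathbf{h}}
\newcommand{\pp}{\mathbf{p}}
\newcommand{\ud}{\,\mathrm{d}}
\newcommand{\Der}{\mathrm{D}}
\DeclareMathOperator{\spt}{spt}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Tan}{Tan}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\Clos}{Clos}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\grad}{grad}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\imag}{Im}

\begin{document}

\title{Pointwise differentiability and singular sets of stationary varifolds
with real density}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper concerns stationary varifolds whose density is at least one but need
not be an integer. Their support is shown to be strongly pointwise
differentiable of every order almost everywhere and to be rectifiable of
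class~$\infty$, in any codimension and in any smooth Riemannian manifold. For
prescribed mean curvature of class $(k,\alpha)$, the optimal order
$(k+2,\alpha)$ is obtained.

Neither conclusion can be upgraded to classical regularity or to analytic
rectifiability. In every dimension greater than one, there are stationary
varifolds in a Euclidean ball, with density between one and two almost
everywhere, whose singular set has positive measure. Thus the almost everywhere
regularity recently established for integral varifolds fails under the
hypotheses of Allard's theorem.
\end{abstract}

\paragraph{MSC-classes 2020} 49Q20 (Primary); 49Q15, 53A10, 35B65 (Secondary).

\section{Introduction}

\emph{Throughout the paper, $m$ and $n$ are integers with $1 \leq m < n$.}
Subsection~\ref{ss:notation} fixes the terminology and
Subsection~\ref{ss:known} reviews earlier work. The differentiability theorem
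is described in Subsection~\ref{ss:positive}, and the examples which delimit it
in Subsection~\ref{ss:negative}.

\subsection{Notation} \label{ss:notation}

The conventions are those of Federer \cite{Fed69} and Allard \cite{All72}. Open
and closed balls are written $\oball ar$ and $\cball ar$, the orthogonal
projection onto a plane $S \in \Gr$ is $S_\natural$, and $\mathbf v(S)$ is the
varifold of multiplicity one on $S$. ``Class $(k,\alpha)$'' means
$\mathscr C^{k,\alpha}_{\mathrm{loc}}$. Linear maps carry the Hilbert--Schmidt
norm. An $m$ dimensional varifold $V$ has weight $\|V\|$, first variation
$\delta V$, generalised mean curvature $\mc(V,\cdot)$, and density
$\Theta_V = \boldsymbol\Theta^m(\|V\|,\cdot)$. It is termed \emph{admissible}
if
\[
 \|\delta V\| \leq \kappa \|V\| \text{ for some $0 \leq \kappa < \infty$},
 \qquad \Theta_V(z) \geq 1 \text{ for $\|V\|$ almost all $z$}.
\]
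A point of $\spt\|V\|$ is \emph{singular} unless $\spt\|V\|$ is an $m$
dimensional submanifold of class~$1$ near that point.

\begin{introdefinition}[Menne {\cite[3.3]{Men19}}]
Suppose $l$ is a positive integer and $0<\alpha\leq 1$. A set $A \subset \R^n$
is \emph{strongly pointwise differentiable of order $(l,\alpha)$ at $a$} if
some submanifold $B$ of class $(l,\alpha)$ contains $a$ and satisfies
\[
 \sup \{ |\dist(z,A)-\dist(z,B)| : z \in \cball ar \} = O(r^{l+\alpha})
 \quad \text{as $r \to 0+$}.
\]
For \emph{order $l$}, one requires class $l$ and the bound $o(r^l)$ instead.
\end{introdefinition}

\subsection{Known results on the support of stationary varifolds}
\label{ss:known}

By Allard \cite[\S\,8]{All72}, the singular set of an admissible varifold is
nowhere dense in the support. Two questions remain after that theorem.

\begin{question}
Suppose $V$ is stationary and admissible, and $A = \spt\|V\|$.
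\begin{enumerate}
\item \label{q:diff} Is $A$ strongly pointwise differentiable of every order at
$\HM^m$ almost all of its points?
\item \label{q:reg} Does the singular set have $\HM^m$ measure zero?
\end{enumerate}
\end{question}

The first was posed for integral varifolds by Menne. He proved the assertion at
almost all points of $A$ lying in a given $m$ dimensional plane, see
\cite[Theorem~C]{Men19}. The second is classical, see Simon
\cite[Chapter~5, Remark~6.4]{Sim18} and Santilli \cite[\S\,1]{San21}.

For \emph{integral} varifolds in Euclidean space, both questions are now
settled. After Menne's second order rectifiability theorem \cite{Men13}, Brena,
De~Lellis, and Franceschini \cite{BDF25} proved rectifiability of class
$\infty$ and approximation to infinite order by a smooth graph at almost every
point. Another proof of smooth rectifiability is due to Kolasi\'nski
\cite{Kol26}. Two recent preprints of OpenAI prove the conjectures of Brena,
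Decio, and De~Lellis \cite{BDD25} on the singular set: it has measure zero
\cite{OAI26a} and dimension at most $m-1$ \cite{OAI26b}. The first of these
also covers round spheres.

For \emph{real} densities, much less was known. Question~\eqref{q:reg} has an
affirmative answer if $m=1$, by Allard and Almgren \cite{AA76}. It also does if
$\Theta_V \leq \beta$ almost everywhere for some $\beta<2$, by Allard and
Duggan \cite[Theorem~2.1]{Dug86}, see \cite[\S\,1]{San21}. In general, the best
result appears to be Santilli's theorem \cite{San21} that admissible varifolds
are rectifiable of class~$2$.

Here, \eqref{q:diff} is answered affirmatively and \eqref{q:reg} negatively.
The proofs do not rely on \cite{BDF25,Kol26,OAI26a,OAI26b}.

\subsection{Higher order differentiability without integrality}
\label{ss:positive}

\begin{citing}[Theorem~A, see \ref{thm:main} and \ref{cor:rect}]
Suppose $k$ is a nonnegative integer, $0<\alpha<1$, $\Omega$ is an open subset
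of $\R^n$, $V$ is an admissible $m$ dimensional varifold in $\Omega$,
$A = \spt\|V\|$, $H : \Omega \times \Gr \to \R^n$ is of class $(k,\alpha)$, and
\[
 \mc(V,z) - H(z,S) \in S \quad \text{for $V$ almost all $(z,S)$}.
\]

Then the following three statements hold.
\begin{enumerate}
\item The set $A$ is strongly pointwise differentiable of order $(k+2,\alpha)$
at $\HM^m$ almost all of its points.
\item Countably many $m$ dimensional submanifolds of class $(k+2,\alpha)$ cover
$\HM^m$ almost all of $A$.
\item If $H$ is of class $\infty$, for instance if $V$ is stationary, then $A$
is strongly pointwise differentiable of every order at $\HM^m$ almost all of
its points, and the covering submanifolds may be taken of class $\infty$.
\end{enumerate}
\end{citing}

Thus both the plane and the integrality are removed from
\cite[Theorem~C]{Men19}. The last statement applies to stationary varifolds in
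arbitrary smooth Riemannian manifolds, see \ref{cor:riemann}; this case is not
covered by \cite{BDF25,OAI26a,OAI26b} even if $V$ is integral. The order
$(k+2,\alpha)$ is optimal and the lower density bound cannot be omitted, see
\ref{rem:sharp}.

The proof improves a comparison surface from one scale to the next, as is done
in \cite{BDF25}. The approximation by Almgren's multiple valued functions used
there requires integer density. It is replaced by \ref{thm:uniform}, a theorem
on uniform convergence of almost harmonic functions on varifolds, which rests
on the mean value inequality alone.

\subsection{Singular sets of positive measure} \label{ss:negative}

\begin{citing}[Theorem~B, see \ref{ex:main}]
Suppose $m \geq 2$ and $0<\varepsilon<1$.

Then there exist a stationary $m$ dimensional varifold $V$ in the open unit
ball of $\R^n$ and a Borel subset $Z$ of $A = \spt\|V\|$ with the following
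three properties.
\begin{enumerate}
\item For $\|V\|$ almost all $z$, either $\Theta_V(z)=2$ or
$1<\Theta_V(z)<1+\varepsilon$.
\item Every point of $Z$ is singular, and
$\HM^m(A \setminus Z) < \varepsilon \HM^m(A) < \infty$.
\item Either one of the following conditions may be prescribed.
\begin{enumerate}
\item The set $Z$ is contained in an $m$ dimensional plane.
\item Every $m$ dimensional real analytic submanifold of $\R^n$ meets $Z$ in a
set of $\HM^m$ measure zero.
\end{enumerate}
\end{enumerate}
\end{citing}

By the results recalled above, neither the dimension two nor the upper density
bound two can be lowered, and the density cannot be made integral. Condition
(3a) shows that contact of infinite order with a plane on a set of positive
measure does not entail regularity at any point of that set. Condition (3b)
shows that ``class $\infty$'' cannot be replaced by ``analytic'' in Theorem~A.
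In particular, the support need not be almost covered by countably many minimal
submanifolds.

The construction starts from a plane or a helicoid of multiplicity two. Along
each member of a dense family of thin strips, the surface is split into two
minimal sheets which rejoin on the far side of the strip. The sheets are given
by explicit Weierstrass data. Their multiplicity is slightly greater than one,
which permits them to meet at a small angle.

Two matters are not addressed: the exponents $\alpha \in \{0,1\}$ in Theorem~A,
and almost everywhere regularity of \emph{integral} varifolds in general
Riemannian manifolds.

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} collects preliminaries. Section~\ref{sec:uniform}
contains the convergence theorem, from which Theorem~A is derived in
Section~\ref{sec:diff}. A single splitting is constructed in
Section~\ref{sec:split}, and Section~\ref{sec:example} assembles the splittings
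to prove Theorem~B. The last two sections are independent of the others.

\section{Preliminaries} \label{sec:prelim}

This section records the classical facts to be used, see \ref{mr:facts}, a mean
value inequality, see \ref{lem:mean}, and a lemma which makes one-sided
closeness to a submanifold two-sided, see \ref{lem:holes}.

\begin{definition} \label{def:flat}
Suppose $V$ is an admissible $m$ dimensional varifold. Denote by $V_{a,r}$ its
image under the map $z \mapsto (z-a)/r$.

Then $a$ is called a \emph{flat point} of $V$ if there are $1 \leq Q<\infty$
and $T \in \Gr$ such that, as $r \to 0+$ and for every $\varepsilon>0$,
\[
 V_{a,r} \to Q\,\mathbf v(T), \qquad
 r^{-m} \|V\| ( \oball ar \cap \{ \Theta_V \leq Q-\varepsilon \} ) \to 0.
\]
\end{definition}

\begin{miniremark} \label{mr:facts}
Suppose $V$ is admissible with constant $\kappa$, and $A = \spt\|V\|$. Then
$\delta V(g) = -\int \mc(V,\cdot) \bullet g \ud\|V\|$ with
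$|\mc(V,\cdot)| \leq \kappa$, and $\mc(V_{a,r},z) = r\,\mc(V,a+rz)$. The
following statements will be used.
\begin{enumerate}
\item \label{i:mono} The function $e^{\kappa r} r^{-m} \|V\|\,\cball zr$ is
nondecreasing in $r$, and $1 \leq \Theta_V<\infty$ everywhere on $A$, see
\cite[5.1, 8.6]{All72}. Hence, if admissible varifolds with a common constant
converge, every interior limit of points of their supports lies in the support
of the limit varifold.
\item \label{i:flat} The varifold $V$ is rectifiable, $\|V\|$ has the same null
sets in $A$ as $\HM^m$, and $\HM^m$ almost all points of $A$ are flat. This
follows from \cite[3.5\,(1), 5.5\,(1)]{All72} and the approximate continuity of
$\Theta_V$, see \cite[2.9.13]{Fed69}.
\item \label{i:const} Any stationary $m$ dimensional varifold in $\R^n$
supported in $T \in \Gr$ is a constant multiple of $\mathbf v(T)$, see
\cite[4.6\,(3)]{All72}.
\end{enumerate}
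\end{miniremark}

\begin{miniremark} \label{mr:laplace}
Suppose $V$ is admissible and $u$ is a function of class $2$ on the ambient
open set with values in a Euclidean space. Define
\[
 \nabla u(z,S) = \Der u(z) \circ S_\natural, \qquad
 \Delta_V u(z,S) = \sum_{i=1}^m \Der^2 u(z)(e_i,e_i) + \Der u(z)\,\mc(V,z),
\]
where $e_1,\ldots,e_m$ is an orthonormal base of $S$. Then
\begin{equation} \label{eq:green}
 \Delta_V |u|^2 = 2|\nabla u|^2 + 2u \bullet \Delta_V u, \qquad
 \int \phi\,\Delta_V u \ud V = \int u\,\Delta_V \phi \ud V
\end{equation}
for real valued $\phi$ of class $2$ with compact support. For real valued $u$,
the second equation is the first variation formula for the field
$\phi \grad u - u \grad\phi$.

Fix a nonincreasing function $\chi : [0,\infty) \to [0,\infty)$ of class
$\infty$ which is constant near $0$, has support in $[0,1)$, and satisfies
$\int_{\R^m} \chi(|x|) \ud x = 1$.
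\end{miniremark}

\begin{lemma} \label{lem:mean}
Suppose $0<\rho\leq 1$, $0<M<\infty$, $V$ is admissible with constant $1$ in a
neighbourhood of $\cball a\rho$, $\|V\|\,\cball as \leq Ms^m$ for
$0<s\leq\rho$, $a \in \spt\|V\|$, and $v$ is a real valued function of class
$2$ such that $0 \leq v \leq M$ and $\Delta_V v \geq -M$ hold $V$ almost
everywhere over $\cball a\rho$.

Then
\[
 \Theta_V(a)\,v(a) \leq \rho^{-m} \int v(z)\,\chi(|z-a|/\rho) \ud\|V\|\,z
 + 2M^2\chi(0)\rho.
\]
\end{lemma}

\begin{proof}
Assume $a=0$. For $0<s\leq\rho$, let
\[
 I(s) = s^{-m} \int v(z)\,\chi(|z|/s) \ud\|V\|\,z, \qquad
 \phi(z) = \int_{|z|}^\infty t\,\chi(t/s) \ud t.
\]
Then $0 \leq \phi \leq \chi(0)s^2/2$ and $\grad\phi(z) = -\chi(|z|/s)z$. With
$\chi$ and $\chi'$ evaluated at $|z|/s$, the inequality $\chi' \leq 0$ gives
$-\Delta_V\phi \geq m\chi + \chi'|z|/s - s\chi$. By \eqref{eq:green},
\[
 s^{m+1} I'(s) = -\int v\,(m\chi + \chi'|z|/s) \ud\|V\|
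 \geq \int \phi\,\Delta_V v \ud V - s \int v\chi \ud\|V\|.
\]
The right hand side is at least $-2M^2\chi(0)s^{m+1}$. Since
$I(0+) = \Theta_V(0)v(0)$, the conclusion follows by integration.
\end{proof}

\begin{remark}
This is a variant of the inequality of Michael and Simon \cite[3.4]{MS73},
which also underlies \cite[7.1]{Men19}. It will matter that the leading
coefficient is exact.
\end{remark}

\begin{lemma} \label{lem:holes}
Suppose $V$ is an admissible $m$ dimensional varifold, $A = \spt\|V\|$, $B$ is
an $m$ dimensional submanifold of class $1$, $a \in A \cap B$,
$1<\beta<\infty$, and $\dist(z,B) = O(|z-a|^\beta)$ as $z \to a$ in $A$.

Then $\sup\{ |\dist(z,A)-\dist(z,B)| : z \in \cball ar \} = O(r^\beta)$ as
$r \to 0+$.
\end{lemma}

\begin{proof}
For small $r$, the points of $A$ and of $B$ nearest to a point of $\cball ar$
lie in $\cball a{2r}$. Hence it suffices to show $\dist(b,A) = O(|b-a|^\beta)$
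as $b \to a$ in $B$.

Otherwise, there would be $b_j \to a$ in $B$ such that $r_j = |b_j-a|$ and
$\rho_j = \dist(b_j,A)>0$ satisfy $r_j^\beta/\rho_j \to 0$. Note
$\rho_j \leq r_j$. By \ref{mr:facts}\,\eqref{i:mono}, a subsequence of
$V_{b_j,\rho_j}$ would converge to a stationary varifold $W$ in $\R^n$ with
$W \neq 0$ and $\|W\|\,\oball 01 = 0$. For fixed $R$, the points
$z \in A \cap \cball{b_j}{R\rho_j}$ would satisfy
$\dist(z,B) = O(r_j^\beta) = o(\rho_j)$ uniformly. As $B$ is of class $1$, this
gives $\dist(z-b_j,\Tan(B,a)) = o(\rho_j)$. Thus
$\spt\|W\| \subset \Tan(B,a)$, in contradiction to
\ref{mr:facts}\,\eqref{i:const}.
\end{proof}

\section{Uniform convergence of almost harmonic functions} \label{sec:uniform}

The purpose of this section is \ref{thm:uniform}. From now on, points of $\R^n$
are written $z = (x,y) \in \R^m \times \R^{n-m}$, $\pp(z) = x$, and $\R^m$ is
identified with the plane $T = \{y=0\}$.

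\begin{theorem} \label{thm:uniform}
Suppose $1 \leq Q<\infty$, $0<\varepsilon_j\leq 1$, $\varepsilon_j \to 0$,
$V_j$ are $m$ dimensional varifolds in $\oball 01$ which are admissible with
constant $\varepsilon_j$, $A_j = \spt\|V_j\|$,
\[
 V_j \to Q\,\mathbf v(T) \text{ in $\oball 01$}, \qquad
 \|V_j\| \{ \Theta_{V_j} \leq Q-\varepsilon \} \to 0
 \text{ for every $\varepsilon>0$},
\]
$f : \R^m \to \R^{n-m}$ is a polynomial function, and
$u_j : \oball 01 \to \R^{n-m}$ are of class $2$ with $|u_j| \leq 1$ on $A_j$
and
\[
 |\Delta_{V_j} u_j - f \circ \pp| \leq \varepsilon_j (1+|\nabla u_j|)
 \quad \text{$V_j$ almost everywhere}.
\]

Then there exists $u : \R^m \cap \oball 01 \to \R^{n-m}$ of class $\infty$ with
$|u| \leq 1$ and $\Delta u = f$ such that, along a subsequence,
\[
 \sup\{ |u_j(z)-u(\pp(z))| : z \in A_j \cap K \} \to 0
 \quad \text{for every compact $K \subset \oball 01$}.
\]
\end{theorem}

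\begin{proof}
Passing to a subsequence, the measures $u_j\|V_j\|$ converge weakly to
$Qu\LM^m$ on $T \cap \oball 01$ for some $u$ with $|u| \leq 1$. For a unit
vector $e \in \R^{n-m}$, define
\[
 v_j = 1 + e \bullet u_j + \varepsilon_j |u_j|^2.
\]
Then $0 \leq v_j \leq 3$ on $A_j$. Writing $f$ for $f \circ \pp$, one obtains
from \eqref{eq:green}
\begin{equation} \label{eq:sub}
\begin{aligned}
 \Delta_{V_j} v_j
 &\geq e \bullet f - 2\varepsilon_j|f| - 3\varepsilon_j(1+|\nabla u_j|)
 + 2\varepsilon_j|\nabla u_j|^2 \\
 &\geq e \bullet f - \varepsilon_j(2|f|+5).
\end{aligned}
\end{equation}

\emph{Firstly, $\Delta u = f$.} Let $\phi \geq 0$ be of class $\infty$ with
compact support in $\oball 01$. The convergence of the varifolds and of their
mean curvatures implies
\[
 \int \Big| \Delta_{V_j}\phi - \sum_{i=1}^m \Der_i\Der_i\phi \Big| \ud V_j
 \to 0.
\]
Hence \eqref{eq:green} and \eqref{eq:sub} yield
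$\int_T (e \bullet u)\,\Delta(\phi|T) \geq \int_T (e \bullet f)\,\phi$. As $e$
may be replaced by $-e$, the equation holds in the sense of distributions. So
$u$ may be taken to be of class $\infty$.

\emph{Secondly, if $z_j \in A_j$, $z_j \to a \in \oball 01$, and
$\liminf \Theta_{V_j}(z_j) \geq Q$, then $a \in T$ and $u_j(z_j) \to u(a)$; the
same holds along subsequences.} By \ref{mr:facts}\,\eqref{i:mono} and
\eqref{eq:sub}, one has $a \in T$, and \ref{lem:mean} applies to $v_j$ at $z_j$
for large $j$ and small $\rho$, with $M$ independent of both. Letting
$j \to \infty$ gives
\[
 Q \limsup_{j\to\infty} (1 + e \bullet u_j(z_j))
 \leq Q\rho^{-m} \int_T (1 + e \bullet u(x))\,\chi(|x-a|/\rho) \ud x
 + 2M^2\chi(0)\rho.
\]
Letting $\rho \to 0$ yields $\limsup e \bullet u_j(z_j) \leq e \bullet u(a)$.
The assertion follows since $e$ is arbitrary.

\emph{Thirdly, $w_j = u_j - u \circ \pp$ satisfies
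$\int_K |w_j|^2 \ud\|V_j\| \to 0$ for compact $K \subset \oball 01$.} Choose
$\delta_j \to 0$ with $\|V_j\|\{\Theta_{V_j} \leq Q-\delta_j\} \to 0$. By the
second assertion, $w_j$ tends to zero uniformly on
$K \cap A_j \cap \{\Theta_{V_j} > Q-\delta_j\}$. Moreover, $|w_j| \leq 2$ on
$A_j$.

Finally, given $K$, choose a compact neighbourhood $K'$ of $K$ in $\oball 01$.
Over $K'$, one has $|\Delta_{V_j}w_j| \leq C(1+|\nabla w_j|)$ with $C$
independent of $j$. By \eqref{eq:green}, $\Delta_{V_j}|w_j|^2$ is therefore
bounded below there, uniformly in $j$. As $\Theta_{V_j} \geq 1$ on $A_j$,
\ref{lem:mean} gives, for some $M$ and all small $\rho$,
\[
 \sup_{A_j \cap K} |w_j|^2 \leq \chi(0)\rho^{-m} \int_{K'} |w_j|^2 \ud\|V_j\|
 + 2M^2\chi(0)\rho.
\]
One concludes by letting first $j \to \infty$ and then $\rho \to 0$.
\end{proof}

\section{Higher order differentiability of the support} \label{sec:diff}

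Theorem~A is proven in this section. Its pointwise part holds at every flat
point, see \ref{thm:main}, and the covering statements are deduced in
\ref{cor:rect}.

\begin{theorem} \label{thm:main}
Suppose $k$, $\alpha$, $\Omega$, $V$, $A$, and $H$ are as in Theorem~A, and $a$
is a flat point of $V$.

Then $A$ is strongly pointwise differentiable of order $(k+2,\alpha)$ at $a$,
and the comparison submanifold has dimension $m$.
\end{theorem}

\begin{proof}
Assume that $a=0$ and that the plane in \ref{def:flat} is $T$. Let $l = k+2$.
For polynomial functions $P : \R^m \to \R^{n-m}$ of degree at most $l$, put
$\|P\| = \sum_{i=0}^l |\Der^i P(0)|$.

By interior estimates for the Poisson equation, there is
$1 \leq \Gamma<\infty$, determined by $m$, $n$, and $k$, with the following
property. If $|u| \leq 1$, $|f| \leq 1$, and $\Delta u = f$ on
$\R^m \cap \oball 01$, where $f$ is a polynomial function of degree at most
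$k$, then the $l$ jet $Y$ of $u$ at $0$ satisfies
\begin{equation} \label{eq:jet}
 \|Y\| \leq \Gamma, \qquad \Delta Y = f, \qquad
 |u(x)-Y(x)| \leq \Gamma|x|^{l+1} \text{ for $|x| \leq 1/2$}.
\end{equation}
Choose $0<\theta\leq 1/2$ with $\Gamma\theta^{1-\alpha} \leq 1/2$, and let
$\Lambda = \Gamma/(1-\theta^\alpha)$.

For small $s>0$, define $V_s = V_{0,s}$, $A_s = \spt\|V_s\|$,
$H_s(z,S) = sH(sz,S)$, and
\[
 \eta = \eta(s) = s^{1/2} + \sup\{ |y| : (x,y) \in A_s \cap \oball 01 \}.
\]
Then $s \leq \eta^2$, and $\eta \to 0$ as $s \to 0$ by
\ref{mr:facts}\,\eqref{i:mono}. Below, $0<r\leq 1$, and $C$ denotes constants
which are independent of $s$, $r$, and the polynomial functions involved. On
$\cball 02 \times \Gr$, the $\mathscr C^{k,\alpha}$ norm of $H_s$ is at most
$Cs$, and
\begin{equation} \label{eq:H}
 |H_s(z,S)-H_s(z',S')| \leq Cs \big( r^{\alpha-1}
 (|z-z'| + |S_\natural-S'_\natural|) + r^{k+\alpha} \big).
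\end{equation}
This is clear if $k \geq 1$. If $k=0$, it follows from
$t^\alpha \leq r^{\alpha-1}t + r^\alpha$ for $t \geq 0$.

\emph{The equation for the height over a polynomial graph.} For
$L \in \Hom(\R^m,\R^{n-m})$, let $S(L)$ be its graph, $N(L)(x,y) = y-Lx$, and
\[
 G(L) = \pp \circ S(L)_\natural \circ \pp^* = (\mathbf 1 + L^*L)^{-1}.
\]
Suppose $\|P\| \leq 2\Lambda\eta$ and $s$ is so small that $|P| \leq 1$ on the
unit ball. Define $w_P(x,y) = y-P(x)$ and, with $L = \Der P(x)$,
\[
 E_P(x) = -\sum_{i,j=1}^m G(L)_{ij}\,\Der_i\Der_j P(x)
 + N(L)\,H_s\big((x,P(x)),S(L)\big).
\]
Let $R_P = E_P + \Delta P$. Since $\Der w_P(z) = N(L)$, one has
\[
 \Delta_{V_s} w_P(z,S) = -\sum_{i,j=1}^m (S_\natural)_{ij}\,\Der_i\Der_j P(x)
 + N(L)\,\mc(V_s,z).
\]
The vector $\mc(V_s,z)-H_s(z,S)$ lies in $S$ and has length at most $Cs$, so
its image under $N(L)$ has length at most $Cs|\nabla w_P|$. Moreover,
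$|z-(x,P(x))| = |w_P(z)|$ and, as $\dist(z',S(L)) \leq |N(L)z'|$ for all $z'$,
\[
 |S_\natural - S(L)_\natural|^2
 = 2\,|S(L)^\perp_\natural \circ S_\natural|^2 \leq 2\,|\nabla w_P(z,S)|^2.
\]
Together with \eqref{eq:H}, this shows, $V_s$ almost everywhere over
$\oball 01$,
\begin{equation} \label{eq:a}
 |\Delta_{V_s} w_P - E_P \circ \pp| \leq
 C\eta\,r^{\alpha-1} (|w_P| + |\nabla w_P|) + C\eta^2 r^{k+\alpha}.
\end{equation}
Next, $G(L) = \mathbf 1 + O(|L|^2)$ implies that the $\mathscr C^{k,\alpha}$
norm of $R_P$ on the unit ball is at most $C(\eta^3+s) \leq C\eta^2$. As
$\Delta P$ has degree at most $k$, the $k$ jet $J_P$ of $E_P$ at $0$ satisfies
\begin{equation} \label{eq:b}
 |E_P(x)-J_P(x)| \leq C\eta^2|x|^{k+\alpha} \quad \text{for $|x| \leq 1$}.
\end{equation}
Finally, suppose $\|P\| \leq \Lambda\eta$, $\|Y\| \leq \Gamma$, and
\begin{equation} \label{eq:step}
 P'(x) = P(x) + \eta\,r^{l+\alpha}\,Y(x/r).
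\end{equation}
Then $\|P'-P\| \leq \Gamma\eta r^\alpha$, and
$|\Der^i(P'-P)(x)| \leq C\eta r^{l+\alpha-i}$ for $|x| \leq r$ and $i \leq 2$.
Using \eqref{eq:H} again, one infers
\begin{equation} \label{eq:c}
 |R_{P'}(x)-R_P(x)| \leq C\eta^2 r^{k+\alpha} \quad \text{for $|x| \leq r$}.
\end{equation}

\emph{The improvement.} Say that $P$ \emph{fits at radius $r$} if
\[
 |w_P| \leq \eta r^{l+\alpha} \text{ on $A_s \cap \oball 0r$}, \qquad
 |E_P| \leq \eta r^{k+\alpha} \text{ on $\R^m \cap \oball 0r$}.
\]
The following will be shown for all sufficiently small $s$. \emph{If
$0<r\leq 1$, $\|P\| \leq \Lambda\eta$, and $P$ fits at radius $r$, then there
is $Y$ with $\|Y\| \leq \Gamma$ such that $P'$, given by \eqref{eq:step}, fits
at radius $\theta r$.}

Suppose this fails for sequences $s_j \to 0$, $r_j$, and $P_j$. Let
$\eta_j = \eta(s_j)$, let $W_j$ be the restriction of $V_{0,s_jr_j}$ to
$\oball 01$, and define
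\[
 u_j(z) = \frac{w_{P_j}(r_jz)}{\eta_j r_j^{l+\alpha}}, \qquad
 f_j(x) = \frac{E_{P_j}(r_jx)}{\eta_j r_j^{k+\alpha}}.
\]
Then $|u_j| \leq 1$ on $\spt\|W_j\|$ and $|f_j| \leq 1$ on the open unit ball.
By \eqref{eq:b}, a subsequence of $f_j$ converges there uniformly to a
polynomial function $f$ of degree at most $k$. Rescaling \eqref{eq:a} gives
\[
 |\Delta_{W_j}u_j - f_j \circ \pp| \leq
 C\eta_j r_j^{\alpha-1} (r_j^2|u_j| + r_j|\nabla u_j|) + C\eta_j
 \leq C\eta_j (1+|\nabla u_j|).
\]
Since $0$ is a flat point and $s_jr_j \to 0$, Theorem~\ref{thm:uniform} applies
and furnishes a further subsequence and a limit $u$. Take $Y$ as in
\eqref{eq:jet} and define $P_j'$ by \eqref{eq:step}. The function
$w_{P_j'}(r_j\,\cdot)/(\eta_jr_j^{l+\alpha})$ equals $u_j - Y \circ \pp$. On
$\spt\|W_j\| \cap \cball 0\theta$, its modulus is at most
\[
 \Gamma\theta^{l+1} + o(1) \leq \theta^{l+\alpha}/2 + o(1).
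\]
By \eqref{eq:c}, the function $E_{P_j'}(r_j\,\cdot)/(\eta_jr_j^{k+\alpha})$
equals $f_j - \Delta Y + O(\eta_j)$, which tends to zero uniformly. Hence
$P_j'$ fits at radius $\theta r_j$ for large $j$, a contradiction.

\emph{The iteration.} Fix a small $s$. As $|E_0| \leq Cs \leq \eta$, the
function $P_0 = 0$ fits at radius $1$. Inductively, one obtains $P_i$ fitting
at radius $\theta^i$ and satisfying
\[
 P_{i+1}(x) - P_i(x) = \eta\,\theta^{i(l+\alpha)}\,Y_i(x/\theta^i), \quad
 \|Y_i\| \leq \Gamma, \quad
 \|P_i\| \leq \Gamma\eta \sum_{j<i} \theta^{j\alpha} \leq \Lambda\eta.
\]
They converge to some $P$, and for $|x| \leq \theta^i$ one estimates
\[
 |P(x)-P_i(x)| \leq C \sum_{j \geq i} \theta^{j(l+\alpha)}\theta^{(i-j)l}
 \leq C\theta^{i(l+\alpha)}.
\]
Therefore $|y-P(x)| \leq C|z|^{l+\alpha}$ for $z \in A_s \cap \oball 01$; in
particular $P(0)=0$. It remains to apply \ref{lem:holes} to $V_s$ and the graph
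of $P$.
\end{proof}

\begin{remark}
The use of minimal graphs, in place of planes, as comparison surfaces at flat
points is due to Brena, De~Lellis, and Franceschini \cite[2.1]{BDF25}. The
iteration with polynomial functions follows the pattern of Caffarelli's
pointwise Schauder estimates \cite{Caf89}.
\end{remark}

\begin{corollary} \label{cor:rect}
The three statements of Theorem~A hold.
\end{corollary}

\begin{proof}
The first statement and the first half of the third follow from \ref{thm:main}
and \ref{mr:facts}\,\eqref{i:flat}. For any set, the points at which it is
strongly pointwise differentiable of order $(l,\alpha)$ with an $m$ dimensional
comparison submanifold are $\HM^m$ almost covered by countably many $m$
dimensional submanifolds of class $(l,\alpha)$, see
\cite[Theorem~B\,(2), 3.4]{Men19}. This gives the second statement.

If $H$ is of class $\infty$, such a covering exists for every $l$. As $A$ is
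rectifiable, it suffices to consider a subset $\{(x,f(x)) : x \in D\}$ of $A$,
where $f$ is of class $1$ and $D$ is a bounded Borel set. A submanifold of
class $l$ is tangent to the graph of $f$ at almost all common points, hence is
a graph near them. So, for each $l$, almost all of $D$ is covered by countably
many sets on which $f$ agrees with a function of class $l$. Selecting finitely
many disjoint compact subsets of these for each $l$, one finds a compact set
$K \subset D$, with $\LM^m(D \setminus K)$ as small as desired, and functions
$f_l$ of class $l$ on $\R^m$ with $f_l|K = f|K$ for all $l$.

Discarding a null set, one may assume that $K$ is the support of the
restriction of $\LM^m$ to $K$. For $i \leq \min\{l,l'\}$, the equation
$\Der^i f_l = \Der^i f_{l'}$ holds almost everywhere on $K$, hence everywhere
on $K$. These derivatives thus form a Whitney field of infinite order. By
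Whitney's extension theorem \cite{Whi34}, $f|K$ extends to a function of class
$\infty$.
\end{proof}

\begin{corollary} \label{cor:riemann}
Suppose $N$ is a Riemannian manifold of class $\infty$, isometrically embedded
in $\R^n$, and $V$ is an $m$ dimensional varifold in $N$ which is stationary in
$N$ and satisfies $\Theta_V \geq 1$ almost everywhere with respect to $\|V\|$.

Then $\spt\|V\|$ is strongly pointwise differentiable of every order at $\HM^m$
almost all of its points, and it is $\HM^m$ almost covered by countably many
$m$ dimensional submanifolds of class $\infty$.
\end{corollary}

\begin{proof}
For $V$ almost all $(z,S)$, the mean curvature of $V$ in $\R^n$ is the trace
over $S$ of the second fundamental form of $N$ at $z$, see \cite[4.4]{All72}.
Locally, this trace extends to a bounded function $H(z,S)$ of class $\infty$,
so Theorem~A applies.
\end{proof}

\begin{remark} \label{rem:sharp}
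The graph of any function of class $(k+2,\alpha)$ satisfies the hypotheses of
Theorem~A locally, with $H((x,y),S)$ equal to its mean curvature over $x$.
Hence the order cannot be raised. The lower density bound is needed as well: if
$e \in T^\perp$ is a unit vector, the planes $T+2^{-j}e$ with multiplicities
$2^{-j}$ form a stationary varifold whose support has a half space as tangent
cone at every point of $T$.
\end{remark}

\section{Splitting a minimal surface along a thin strip} \label{sec:split}

The building block for Theorem~B is constructed in \ref{lem:block}. The period
problem that arises is solved beforehand in \ref{lem:period}. In the remaining
two sections, $\R^2 = \C$ has the coordinates $z = \xi+i\eta$ or $\zeta = u+iv$,
and $\R^3 = \C \times \R$ with $e = (0,1)$.

\begin{miniremark} \label{mr:weier}
Fix $\vartheta \in \{0,1\}$ and define a plane or a helicoid by
\[
 X(z) = (\xi,\eta) \text{ if $\vartheta=0$}, \qquad
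 X(z) = (e^{i\eta}\sinh\xi,\eta) \text{ if $\vartheta=1$}.
\]
Then $X$ is a conformal harmonic embedding with $|X(z)| \geq |z|$. For real
$c$, one has $X(z+ic) = \varrho_c X(z) + ce$, where $\varrho_c$ is the rotation
about $e$ through the angle $\vartheta c$.

Entire functions $p$ and $q$ determine, up to a constant, the harmonic map
\[
 Y = \Big( \tfrac12 \textstyle\int p^2 \ud\zeta
 + \tfrac12 \overline{\int q^2 \ud\zeta},\ \imag \int pq \ud\zeta \Big)
 : \C \to \R^3.
\]
Its partial derivatives
\begin{equation} \label{eq:weier}
 \partial_u Y = \big( \tfrac12(p^2+\bar q^2), \imag pq \big), \qquad
 \partial_v Y = \big( \tfrac i2(p^2-\bar q^2), \re pq \big)
\end{equation}
are orthogonal and both have length $(|p|^2+|q|^2)/2$.
\end{miniremark}

\begin{lemma} \label{lem:period}
Suppose $J = [-\pi/2,\pi/2]$ and $\delta>0$.

Then there exist $0<\lambda<\delta$, $0 \leq \mu \leq 1/2$, and $N \geq 1$ such
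that the functions
\[
 a(v) = \lambda(1-\mu e^{-N\cos v}), \quad
 b(v) = \lambda(1-\mu e^{N\cos v}), \quad
 \psi(v) = \tfrac12 \textstyle\int_0^v (a^2-b^2)
\]
satisfy
\[
 \int_J (a^2+b^2) = 2\pi, \qquad \int_J ab\cos(\vartheta\psi) = 0.
\]
\end{lemma}

\begin{proof}
Given $\mu$ and $N$, the first equation determines $\lambda>0$, which depends
continuously on $\mu$. Let $\Psi(\mu,N)$ be the second integral. On $J$, one has
$\lambda/2 \leq a \leq \lambda$ and $b \leq \lambda$, hence $\lambda^2 \leq 8$.
As $a$ and $b$ are even, $\int_0^{\pi/2}(a^2+b^2) = \pi$. So $|\psi| \leq \pi/2$
and $\cos(\vartheta\psi) \geq 0$ on $J$.

Let $d = \lambda-b = \lambda\mu e^{N\cos v}$, and let $C$ denote absolute
constants. From $\int_J d^2 \leq C$ and $1-v^2/2 \leq \cos v \leq 1-v^2/4$ on
$J$, one obtains
\begin{equation} \label{eq:laplace}
 \sup_J d = \lambda\mu e^N \leq CN^{1/4}, \qquad \int_J d \leq CN^{-1/4}.
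\end{equation}

If $\mu=0$, then $a=b=1$ and $\Psi = \pi$. If $\mu=1/2$ and $N$ is large, then
for $|v| \leq 1/N$ one has $b(v) \leq -\lambda e^N/4$ and, by
\eqref{eq:laplace}, $|\psi(v)| \leq CN^{-1/2} \leq 1$. Since $ab \leq \lambda^2$
on $J$, it follows that
\[
 \Psi(1/2,N) \leq \lambda^2 \big( \pi - e^N/(8N) \big) < 0.
\]
Hence, for every large $N$, there is $\mu$ with $\Psi(\mu,N)=0$.

For this choice, substituting $b = \lambda-d$ gives
\[
 \int_J a\cos(\vartheta\psi) = \lambda^{-1} \int_J ad\cos(\vartheta\psi)
 \leq \int_J d \leq CN^{-1/4}.
\]
On the other hand, for $0 \leq v \leq 1/4$, one has
$\psi(v) \leq \lambda^2v/2 \leq 1$ and
\[
 \psi(v) \geq -\tfrac12 \textstyle\int_0^{\pi/2} b^2
 = -\pi/2 + \tfrac12 \int_0^{\pi/2} a^2 \geq -\pi/2 + \pi\lambda^2/16,
\]
whence $\cos(\vartheta\psi(v)) \geq \lambda^2/16$. Consequently
$\lambda^3/128 \leq CN^{-1/4}$, and $\lambda<\delta$ for large $N$.
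\end{proof}

\begin{lemma} \label{lem:block}
Suppose $\Sigma = \{|\xi| \leq 2\}$, $c \in \R$, and $0<\delta<1/2$.

Then there exist $0<t<\delta$, a function $\omega : \R \to (0,\delta)$ of class
$\infty$, and maps $E^+,E^- : \Sigma \to \R^3$ with
$\sup|E^\pm| + \Lip E^\pm \leq \delta$ such that
$O = \{|\eta-c|<\omega(\xi)\}$ has the following three properties.
\begin{enumerate}
\item \label{b:const} One has $E^\pm = 0$ where $\eta \leq c-\omega(\xi)$, and
$E^\pm = -2\pi(\sin t)^2e$ where $\eta \geq c+\omega(\xi)$.
\item \label{b:min} The maps $X+E^\pm$ are conformal and harmonic on
$\Sigma \cap O$, and of class $\infty$ up to the boundary.
\item \label{b:jump} On $\Sigma \cap \partial O$, the normal derivatives taken
from within $O$ satisfy
\[
 \partial_\nu(X+E^+) + \partial_\nu(X+E^-) = 2\cos(2t)\,\partial_\nu X,
\]
and the limiting tangent planes of $X+E^+$ and $X+E^-$ are distinct.
\end{enumerate}
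\end{lemma}

\begin{proof}
Replacing $E^\pm$ by $\varrho_cE^\pm(\cdot-ic)$ reduces the problem to $c=0$.
Take $\lambda$, $\mu$, $N$, $a$, $b$, $\psi$, and $J$ from \ref{lem:period} with
$4\lambda^2<\delta$, and define entire functions
\[
 g(\zeta) = \lambda(1-\mu e^{-N\cosh\zeta}), \quad
 f(\zeta) = \textstyle\int_0^\zeta g^2, \quad
 p = ge^{\vartheta f/2}, \quad q = ge^{-\vartheta f/2}.
\]
All four are real on the real axis. Moreover, $g$ has period $2\pi i$,
$g(iv) = a(v)$, and $g(iv-i\pi) = b(v)$. The first equation of
\ref{lem:period} means $f(\zeta+2\pi i) = f(\zeta)+2\pi i$. So $p$ and $q$ are
multiplied by $(-1)^\vartheta$ when $2\pi i$ is added to $\zeta$.

\emph{The strip.} Let $W = \{|v|<\pi/2\}$. On $\Clos W$, one has
$\re\cosh\zeta \geq 0$, hence $|g-\lambda| \leq \lambda/2$, and therefore
\[
 \re f' \geq \lambda^2/8, \qquad |f'| \leq 9\lambda^2/4.
\]
As $W$ is convex, $f|\Clos W$ is bi-Lipschitzian. It maps the lines
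$v = \pm\pi/2$ onto graphs $\eta = \pm\omega(\xi)$, where $\omega$ is of class
$\infty$ and $0<\omega\leq 4\lambda^2$. Thus $f$ maps $W$ conformally onto $O$.

\emph{The sheets.} Let $\tilde p(\zeta) = p(\zeta-i\pi)$ and
$\tilde q(\zeta) = q(\zeta-i\pi)$. For real $t$, define
\[
 p_t = p\cos t + \tilde q\sin t, \qquad q_t = q\cos t - \tilde p\sin t.
\]
Let $Y_t$ be associated with $(p_t,q_t)$ as in \ref{mr:weier}, normalised by
$Y_t(-i\pi/2) = X(f(-i\pi/2))$. Since $p^2 = f'e^{\vartheta f}$,
$q^2 = f'e^{-\vartheta f}$, and $pq = f'$, one has $Y_0 = X \circ f$.

On either boundary line of $W$, there holds $\tilde p = \sigma\bar p$ and
$\tilde q = \sigma\bar q$, with $\sigma=1$ on the upper line and
$\sigma = (-1)^\vartheta$ on the lower one. Inserting this into
\eqref{eq:weier} yields, on $\partial W$,
\begin{equation} \label{eq:bjorling}
 \partial_uY_t = \partial_uY_0, \qquad
 \partial_vY_t = \cos(2t)\,\partial_vY_0 + \sigma\sin(2t)\,\mathbf n,
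\end{equation}
where $\mathbf n = (ip\bar q, (|q|^2-|p|^2)/2)$. The vector $\mathbf n$ has
length $(|p|^2+|q|^2)/2>0$. It is orthogonal to $\partial_uY_0$ and
$\partial_vY_0$, because every $Y_t$ is conformal.

\emph{The period.} By \eqref{eq:bjorling}, $Y_t-Y_0$ vanishes on the lower line
and is constant on the upper line. This constant is computed along the
imaginary axis. Let $\phi(v) = \int_0^v a^2$, so that $f(iv) = i\phi(v)$ and
$\phi(v)-\phi(v-\pi) = \pi+2\psi(v)$. At $iv$, one has
\[
 p = \bar q = a(v)\,e^{i\vartheta\phi(v)/2}, \qquad
 \tilde p = \overline{\tilde q} = b(v)\,e^{i\vartheta\phi(v-\pi)/2}.
\]
Hence \eqref{eq:weier} gives
\[
 \partial_v(Y_t-Y_0)(iv) = \Big( i\sin(2t)\,ab\,e^{i\vartheta(\pi/2+\psi)},\
 -(\sin t)^2(a^2+b^2) \Big).
\]
As $ab$ is even and $\psi$ is odd, \ref{lem:period} shows that the integral of
this expression over $J$ equals $-2\pi(\sin t)^2e$. This value is the same for
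$t$ and $-t$.

Define $E^\pm = (Y_{\pm t}-Y_0) \circ (f|W)^{-1}$ on $\Sigma \cap O$, and by
\eqref{b:const} on the rest of $\Sigma$. These maps are continuous and satisfy
\eqref{b:min}. For $0<t<\pi/4$, property \eqref{b:jump} follows from
\eqref{eq:bjorling} and the conformality of $f$. Finally, $Y_t \to Y_0$ in
$\mathscr C^1$ on the compact set $\Clos W \cap f^{-1}[\Sigma]$ as $t \to 0$.
Since $\Sigma$ is convex, $\sup|E^\pm| + \Lip E^\pm \leq \delta$ for small $t$.
\end{proof}

\begin{remark}
Equation \eqref{eq:bjorling} says that $Y_t$ solves Bj\"orling's problem for a
constant angle, see \cite[Chapter~3]{DHS10}. Writing the derivative of the
conformal map as a square, so that arc length continues analytically, is a
device from the theory of quadrature domains for arc length, see Gustafsson
\cite{Gus87}.
\end{remark}

\section{Singular sets of positive measure} \label{sec:example}

In this section, infinitely many disjoint splittings are performed at once. The
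choices $\vartheta=0$ and $\vartheta=1$ lead to conditions (3a) and (3b) of
Theorem~B respectively.

\begin{example} \label{ex:main}
Suppose $m \geq 2$ and $0<\varepsilon<1$.

Then there exist $V$ and $Z$ with the properties listed in Theorem~B.
\end{example}

\begin{proof}[Construction]
Consider first $m=2$ and $n=3$. Let $U = \R^3 \cap \oball 01$ and
$D = (-2,2)^2$. Choose $0<c_0\leq 1$ with $|X(z)-X(z')| \geq c_0|z-z'|$ on
$\Clos D$. Let $0<\delta<c_0/10$ be small, depending on $\varepsilon$, $m$, and
$n$.

Choose pairwise disjoint, nondegenerate compact intervals $I_1,I_2,\ldots$ in
$(-2,2)$ with dense union and total length less than $\delta$, and let
$K = (-2,2) \setminus \bigcup_j I_j$. Apply \ref{lem:block} at the centre of
each $I_j$ to obtain $t_j$, $O_j$, and $E_j^\pm$ with
\[
 \Clos O_j \subset \{\eta \in I_j\}, \qquad t_j \leq 2^{-j}\delta, \qquad
 \sup|E_j^\pm| + \Lip E_j^\pm \leq 2^{-j}\delta.
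\]
On $\Clos D$, define $F = \Clos D \setminus \bigcup_j O_j$ and
\[
 \Phi^\pm = X + \sum_{j=1}^\infty E_j^\pm, \qquad
 \theta = 1/\cos(2t_j) \text{ on $O_j$}, \qquad \theta = 1 \text{ on $F$}.
\]
The maps $\Phi^\pm$ are bi-Lipschitzian, with constants independent of
$\delta$, and they agree on $F$. On $O_j$, they differ from $X+E_j^\pm$ by a
common constant, and $\Der\Phi^\pm = \Der X$ almost everywhere on $F$. So they
are conformal almost everywhere. Moreover, $\Phi^\pm(z) \in U$ implies
$|z|<1+\delta$.

Let $V$ be the restriction to $U$ of the sum of the two varifolds parametrised
by $\Phi^\pm$ with multiplicity $\theta$. That is, for continuous $\varphi$
with compact support in $U \times \mathbf G(3,2)$,
\[
 V(\varphi) = \sum_\pm \int_D \theta\,\varphi(\Phi^\pm,\im\Der\Phi^\pm)\,
 \tfrac12|\Der\Phi^\pm|^2 \ud\LM^2.
\]
Then $A = \spt\|V\| = U \cap (\Phi^+[D] \cup \Phi^-[D])$. Define
$Z = U \cap \Phi^+[D \cap \{\eta \in K\}]$.

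\emph{Stationarity.} Let $g : U \to \R^3$ be of class $\infty$ with compact
support. By conformality,
\[
 \delta V(g) = \sum_\pm \int_D \theta\,\Der\Phi^\pm \bullet
 \Der(g \circ \Phi^\pm) \ud\LM^2.
\]
Consider the same expression with only the first $i$ splittings performed. The
two maps are then harmonic off the curves $\partial O_1,\ldots,\partial O_i$,
and their compositions with $g$ have compact support in $D$. Integration by
parts leaves integrals over these curves of the scalar product of a common
value of $g$ with
\[
 \big( \partial_\nu(X+E_j^+) + \partial_\nu(X+E_j^-) \big)/\cos(2t_j)
 - 2\,\partial_\nu X.
\]
This vanishes by \ref{lem:block}\,\eqref{b:jump}. As $i \to \infty$, the maps,
their derivatives, and the multiplicities converge in $\mathbf L_\infty$. Hence
$\delta V(g) = 0$.

\emph{Density.} At $\HM^2$ almost every point of $A$, the density is the sum of
the values of $\theta$ at its preimages under $\Phi^+$ and $\Phi^-$. Suppose
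$\Phi^+(z) = \Phi^-(z')$, so that $|z-z'| \leq 2\delta/c_0 < 1/2$. If the
segment from $z$ to $z'$ contains a point $z''$ of $F$, then
\[
 c_0|z-z'| \leq |X(z)-X(z')| \leq \delta|z-z''| + \delta|z''-z'|
 = \delta|z-z'|,
\]
so $z=z' \in F$. Otherwise, $z$ and $z'$ lie in the same $O_j$. In particular,
$\Theta_V = 2$ almost everywhere on $U \cap \Phi^+[F]$.

Next, the embedded analytic surfaces $M^\pm = \Phi^\pm[D \cap O_j]$ meet within
$U$ in a null set. Indeed, consider the set of points of the connected set
$O_j \cap \{|\xi|<3/2\}$ having a neighbourhood which $\Phi^+$ maps into $M^-$.
This set is open. By the preceding paragraph, the images of its limit points in
$O_j \cap \{|\xi|<3/2\}$ lie in $M^-$, so by analyticity it is also relatively
closed. If $M^+ \cap M^- \cap U$ had positive measure, the set would be
nonempty, hence all of $O_j \cap \{|\xi|<3/2\}$. The limiting tangent planes of
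$M^+$ and $M^-$ along $\partial O_j$ would then agree, contrary to
\ref{lem:block}\,\eqref{b:jump}. Therefore $\Theta_V = 1/\cos(2t_j)$ almost
everywhere on $U \cap M^\pm$, and property (1) holds for small $\delta$.

\emph{Singular points.} At a point of $U \cap \Phi^+[D \cap \partial O_j]$, the
tangent cone of $A$ contains two half planes which span $\R^3$, by
\ref{lem:block}\,\eqref{b:jump}. Such points are thus singular. Every point of
$K$ is the limit of a sequence of distinct intervals $I_j$, so every point of
$Z$ is a limit of such points. As the singular set is relatively closed, it
contains $Z$. Moreover, $A \setminus Z$ is contained in the union of the sets
$\Phi^\pm[D \cap \{\eta \notin K\}]$. Hence $\HM^2(A \setminus Z) \leq C\delta$,
whereas $1/C \leq \HM^2(A) \leq C$, with $C$ independent of $\delta$. This
gives property (2).

\emph{The position of $Z$.} For $\eta \in K$, \ref{lem:block}\,\eqref{b:const}
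shows
\[
 \Phi^\pm(z) = X(z) - \tau(\eta)e, \qquad
 \tau(\eta) = \sum_{j \,:\, \sup I_j<\eta} \tau_j, \qquad
 \tau_j = 2\pi(\sin t_j)^2 > 0.
\]
If $\vartheta=0$, then $Z$ lies in the plane $\im X$, which is (3a).

Suppose $\vartheta=1$. Some $I_j$ lies between any two points of $K$, so
$\tau|K$ is injective. The set $\tau[K]$ lies in $[0,\sum_j\tau_j]$ and omits
pairwise disjoint subintervals of lengths $\tau_j$, so $\LM^1(\tau[K]) = 0$. On
the open set $U' = \{(w,y) \in \C \times \R : \re w \neq 0\}$, define the
analytic function
\[
 \Xi(w,y) = \arctan(\imag w/\re w) - y.
\]
The points $\Phi^+(z)$ of $Z$ have $|\eta|<\pi/2$. Those with $\xi=0$ form a
null set, and the others lie in $U'$ and satisfy
$\Xi(\Phi^+(z)) = \tau(\eta)$. Thus $\Xi[Z \cap U']$ is a null set, and each
level set of $\Xi$ meets $Z$ in a subset of a line.

Let $M$ be a connected analytic surface in $U'$. If $\Xi|M$ is constant, then
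$\HM^2(Z \cap M) = 0$ by the last observation. Otherwise, the differential of
$\Xi|M$ is nonzero almost everywhere. Then preimages of null sets under $\Xi|M$
are null, and again $\HM^2(Z \cap M) = 0$. The intersection of an arbitrary
analytic surface with $U'$ has countably many components, so (3b) follows.

\emph{Higher dimensions.} For general $m$ and $n$, take the products of $V$ and
$Z$ with $\R^{m-2}$, include $\R^{m+1}$ in $\R^n$, and restrict to the unit
ball. Stationarity, the values of the density, and singularity of the points
are preserved. The area bounds follow from the bi-Lipschitzian maps
$\Phi^\pm \times \mathbf 1_{\R^{m-2}}$. The proof of (3b) applies to $m$
dimensional $M$ once $\Xi$ is regarded as a function of the first three
coordinates; its level sets then meet $Z$ in subsets of affine planes of
dimension $m-1$.
\end{proof}

\begin{remark}
At almost every point of $Z$, the varifold has a unique tangent plane of
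multiplicity two, the set $\{\Theta_V \neq 2\}$ has $\|V\|$ density zero, and
the support is strongly pointwise differentiable of every order by Theorem~A.
Nevertheless, all these points are singular.
\end{remark}

\end{document}
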